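\documentclass{amsart}

\usepackage{amsfonts,amssymb,amstext}
\usepackage[a4paper,margin=3.4cm]{geometry}
\usepackage{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\cc}{{\mathbb{C}}}
\newcommand{\bb}{{\mathbb{B}}}
\newcommand{\hh}{{\mathbb{H}}}
\newcommand{\G}{{\mathbb{G}}}
\newcommand{\hm}{{\mathcal{H}}}
\newcommand{\escpr}[1]{\langle#1\rangle}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\nh}{\nabla_{H}}
\newcommand{\nt}{\nabla_{H}^{\top}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

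\begin{document}

\title[Minimal hypersurfaces in Carnot groups]{Area bounds and isoperimetric inequalities for minimal hypersurfaces in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C17, 53C42, 49Q20}
\keywords{Carnot group, Heisenberg group, minimal hypersurface, density estimate, isoperimetric inequality, Michael--Simon inequality, calibration}

\begin{abstract}
Let $\G$ be a Carnot group of homogeneous dimension $Q$. We prove by calibration that a minimal hypersurface has area at least $c\,r^{Q-1}$ in any ball of radius $r$ centered on it and not reaching its boundary, with $c>0$ depending only on $\G$. The same holds at small scales when the mean curvature is bounded. We then show that the isoperimetric inequality for minimal hypersurfaces, and with it the Michael--Simon inequality, holds only if $\G$ is abelian. Every other Carnot group, and in particular every Heisenberg group $\hh^n$, contains smooth compact embedded minimal hypersurfaces of area one whose boundary has arbitrarily small measure.
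\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

It was shown in the early seventies by W.~K.~Allard \cite{allard}, and by J.~H.~Michael and L.~M.~Simon \cite{ms}, that two basic estimates for hypersurfaces of $\rr^Q$ follow from the monotonicity formula. The first one is a lower bound for the area. If $\Sg$ is minimal, properly immersed in a ball $B(p,r)$, and contains $p$, then
\begin{equation}
\label{eq:density}
\tag{*}
A(\Sg)\ge c\,r^{Q-1}.
\end{equation}
The second one is an isoperimetric inequality. If $\Sg$ is compact, with mean curvature $H$ and boundary of measure $L(\ptl\Sg)$, then
\begin{equation}
\label{eq:ms}
\tag{**}
A(\Sg)^{(Q-2)/(Q-1)}\le C\,\Big(L(\ptl\Sg)+\int_\Sg|H|\,dA\Big).
\end{equation}
The optimal constant for minimal $\Sg$ was found by S.~Brendle \cite{brendle}. Much of the compactness and regularity theory of critical points of the area rests on these two estimates.

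Both statements make sense, and are invariant under dilations, in a Carnot group $\G$ of homogeneous dimension $Q$. The isoperimetric inequality for subsets of $\G$ is classical, see \cite{gn}. Its sharp form in the Heisenberg group $\hh^n$, going back to a conjecture of P.~Pansu \cite{pansu}, was proven by M.~Ritor\'e \cite{ritore} for sets lying between a horizontal disk and the vertical cylinder over it. A proof for all sets has recently been announced by W.-C.~Chen, W.-T.~Kao and C.-K.~Lien \cite{ckl1}, \cite{ckl2}. Much less is known about the estimates on hypersurfaces, because no general monotonicity formula is available.

Several partial results have been obtained. For boundaries of perimeter minimizers and of isoperimetric sets, \eqref{eq:density} follows by comparison, see G.~P.~Leonardi and S.~Rigot \cite{lr}. This argument does not apply to hypersurfaces which are merely critical points. L.~Capogna and N.~Garofalo \cite{cg} proved lower area bounds for classes of smooth boundaries, with constants depending on the boundary. D.~Danielli, N.~Garofalo and D.-M.~Nhieu developed a calculus on hypersurfaces \cite{dgn1}, and proved a monotonicity property for a class of minimal surfaces of $\hh^1$, the graphical strips \cite{dgn2}. F.~Montefalcone \cite{mon1}, \cite{mon2} obtained inequalities in the spirit of \eqref{eq:ms} containing further terms, which involve non-horizontal components of the normal or of the conormal. In $\hh^1$, inequality \eqref{eq:ms} fails for an elementary reason: a vertical plane has only one horizontal direction. This obstruction disappears in $\hh^n$, $n\ge2$, whose vertical hyperplanes are themselves Carnot groups and satisfy \eqref{eq:ms}. As far as we know, neither \eqref{eq:density} nor \eqref{eq:ms} had been decided in these groups.

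In this paper we decide both questions in every Carnot group, and the answers are opposite. We prove in Theorem~\ref{th:area} that \eqref{eq:density} always holds, with $c$ depending only on $\G$, for immersed $C^2$ hypersurfaces with mean curvature bounded by $1/r$. No stability or minimizing property is assumed, and singular points are allowed. A diameter bound and a compactness property follow in Corollary~\ref{cor:compact}. We prove in Theorem~\ref{th:counter} that \eqref{eq:ms} fails in every non-abelian Carnot group, even for smooth embedded minimal hypersurfaces without singular points. Their area is not bounded by any function of $L(\ptl\Sg)$. In $\hh^n$, $n\ge2$, even the linear inequality $A(\Sg)\le C\,L(\ptl\Sg)$ fails for minimal hypersurfaces contained in the unit ball. By Corollary~\ref{cor:closed}, inequality \eqref{eq:ms} also fails for embedded hypersurfaces without boundary, so the failure does not depend on how $\ptl\Sg$ is measured.

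The proof of Theorem~\ref{th:area} starts from the calibration in \cite{ritore}, which is the horizontal unit normal to the vertical translates of a hemisphere. A general hypersurface $\Sg$ is not a graph, and its translates in a fixed direction do not form a foliation. We use instead the envelopes of all its left translates, which are the level sets of the distance to $\Sg$ for a \emph{right}-invariant Riemannian metric. Their horizontal unit normal has divergence bounded from above, and this replaces the monotonicity formula. Regularizing by left translations is a known device in the theory of viscosity solutions on Carnot groups, see \cite{wang}, \cite{cc}. We combine it with De Giorgi's classical differential inequality for volumes and an induction on the scale.

The examples in Theorem~\ref{th:counter} are invariant under screw motions of $\hh^n$, which reduces the problem to a Riemannian one in the unit ball of $\cc^n$, as in W.-Y.~Hsiang and H.~B.~Lawson \cite{hl}. There we minimize area among the sets which the rotation by the angle $\pi/k$ exchanges with their complement. This forces an area of order $k$. Near the unit sphere, however, the orbits of the screw motions become horizontal, and the area density drops to order $\sqrt k$. So the hypersurface can be cut there at a small cost. The competitors showing this are defined by homogeneous polynomials of degree $k$. The role of the scale $k^{-1/2}$ for such polynomials is familiar from the work of S.~K.~Donaldson \cite{donaldson} and of B.~Shiffman and S.~Zelditch \cite{sz}.

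Section~\ref{sec:prelim} contains the definitions and some auxiliary lemmas. Theorem~\ref{th:area} is proven in section~\ref{sec:area}, and Theorem~\ref{th:counter} in section~\ref{sec:counter}. These two sections are independent of each other.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Carnot groups}

A \emph{Carnot group} $\G$ is a simply connected Lie group whose algebra of left-invariant vector fields splits as $V_1\oplus\dots\oplus V_s$, with $[V_1,V_j]=V_{j+1}$ and $V_{s+1}=0$. We assume $\dim\G\ge2$ and denote the identity by $0$. We fix any inner product on $V_1$, with orthonormal basis $X_1,\dots,X_m$, and extend it to a left-invariant Riemannian metric $\escpr{\cdot,\cdot}$ making the layers orthogonal. The Riemannian volume $dv$ is a Haar measure, and $|E|$ is the volume of a set $E$. The projection of a vector $U$ to $V_1$ is $U_H$, and $\nh f=\sum_i(X_if)X_i$.

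The Carnot--Carath\'eodory distance is denoted by $d$, its open balls by $B(p,r)$, and $B_r:=B(0,r)$. The dilation of ratio $\lambda$ multiplies $d$ by $\lambda$ and the volume by $\lambda^Q$, where $Q=\sum_jj\dim V_j$. A \emph{test function} is a compactly supported function which is Lipschitz for $d$. We shall use the Sobolev and relative isoperimetric inequalities \cite{gn}
\begin{gather}
\label{eq:sobolev}
\|f\|_{Q/(Q-1)}\le C_S\int|\nh f|\,dv,\\
\label{eq:relative}
\min\{|E\cap B_1|,|B_1\setminus E|\}^{(Q-1)/Q}\le C\,|\ptl E|(B_1),
\end{gather}
where $f$ is a test function and $|\ptl E|$ is the sub-Riemannian perimeter of $E$.

\subsection{Area and boundary measure}

Let $\Sg$ be an immersed $C^2$ hypersurface with local unit normal $N$ and Riemannian measure $d\Sg$. Its \emph{area} $A$ is the measure $dA=|N_H|\,d\Sg$, counted with multiplicity. It coincides with the perimeter when $\Sg$ bounds a set. The \emph{singular set} is $\Sg_0=\{N_H=0\}$. For a function $\varphi$ we write
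\[
\nu_\varphi:=\nh\varphi/|\nh\varphi|.
\]
If $\Sg$ is locally a regular level set of $\varphi$, its \emph{mean curvature} on $\Sg\setminus\Sg_0$ is
\begin{equation}
\label{eq:H}
H=\divv\nu_\varphi=|\nh\varphi|^{-1}\tr_{\nu_\varphi^\perp}(X_iX_j\varphi),
\end{equation}
where the trace is taken on the orthogonal complement of $\nu_\varphi$ in $V_1$.

The natural measure of a submanifold $\Gamma$ of codimension two is
\[
L(\Gamma):=\int_\Gamma|(N_1)_H\wedge(N_2)_H|\,d\Gamma,
\]
where $N_1,N_2$ is an orthonormal basis of its normal space. Dilations multiply $A$ by $\lambda^{Q-1}$ and $L$ by $\lambda^{Q-2}$. For a smooth function $f$ on $\Sg$, let $\nt f$ be the projection of its gradient to the horizontal tangent space of $\Sg$. The Riemannian coarea formula gives
\begin{equation}
\label{eq:coarea}
\int h\,|\nh\varphi|\,dv=\int_\rr\int_{\{\varphi=\tau\}}h\,dA\,d\tau,\qquad
\int_\Sg|\nt f|\,dA=\int_\rr L(\{f=\tau\})\,d\tau.
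\end{equation}

\subsection{Hypersurfaces with bounded mean curvature}

In this subsection, the words Lipschitz and semiconcave refer to local coordinates.

\begin{lemma}
\label{lem:nonzero}
If $u$ is locally semiconcave and $\nabla u\neq0$ a.e., then $\nh u\neq0$ a.e.
\end{lemma}

\begin{proof}
For every smooth vector field $V$, the function $Vu$ is locally bounded and of locally bounded variation. The absolutely continuous part of the derivative of such a function vanishes a.e.\ on its zero set \cite[Prop.~3.92]{afp}. So if $Vu=Wu=0$ a.e.\ on a set, then $[V,W]u=0$ a.e.\ on that set. Since $V_1$ generates the Lie algebra, $\nabla u=0$ a.e.\ on $\{\nh u=0\}$.
\end{proof}

A \emph{foliation by translates} of $\Sg$ is a $C^2$ function $\varphi$ without critical points, defined on an open set, whose level sets are open pieces of left translates of $\Sg$. If $S\subset\Sg$ is a small embedded piece and the right-invariant field generated by $v$ is transversal to $S$, then $\varphi(\exp(\tau v)y)=\tau$, $y\in S$, defines such a foliation. Lemma~\ref{lem:nonzero} and Fubini's theorem then show that $\Sg_0$ is negligible for $d\Sg$. Hence the first variation $A'(0)$ of the area of an embedded piece $S$ exists along the flow of any $C^1$ vector field $U$ whose support meets $S$ in a compact set.

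We say that $\Sg$ has \emph{mean curvature bounded by $\La$} if, for all such $S$ and $U$,
\[
|A'(0)|\le\La\int_S|\escpr{U,N}|\,dS,
\]
and that $\Sg$ is \emph{minimal} if one can take $\La=0$. A dilation of ratio $\lambda$ replaces $\La$ by $\La/\lambda$. When $\Sg_0=\emptyset$ we have $A'(0)=\int H\escpr{U,N}\,dS$, and the condition means $|H|\le\La$. It also reduces to $|H|\le\La$ on $\Sg\setminus\Sg_0$ for every $C^2$ hypersurface of $\hh^n$, $n\ge2$, because there $\Sg_0$ has codimension at least two in $\Sg$, see \cite{chy}.

Inequalities for $\divv\nu_\varphi$ are understood in the sense of distributions. By convolution, they can be tested against any non-negative test function.

\begin{lemma}
\label{lem:foliation}
If $\Sg$ has mean curvature bounded by $\La$, and $\varphi$ is a foliation by translates of $\Sg$, then $|\divv\nu_\varphi|\le\La$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth with compact support, and let $\Psi_\eps$ be the flow of $U=\chi\,\nabla\varphi/|\nabla\varphi|^2$. Then $\varphi\circ\Psi_{-\eps}=\varphi-\eps\chi+o(\eps)$ in $C^1$, and the level sets of this function are the images under $\Psi_\eps$ of the level sets $S_\tau$ of $\varphi$. We differentiate $\int|\nh(\varphi\circ\Psi_{-\eps})|\,dv$ at $\eps=0$, using \eqref{eq:coarea} and dominated convergence. Since left translations preserve $A$ and the Riemannian metric, we get
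\[
\Big|\int\escpr{\nu_\varphi,\nh\chi}\,dv\Big|\le\La\int_\rr\int_{S_\tau}\frac{|\chi|}{|\nabla\varphi|}\,dS_\tau\,d\tau=\La\int|\chi|\,dv.\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:min}
Let $u$, $w$ be Lipschitz functions on an open set, whose horizontal gradients are non-zero a.e. If $\divv\nu_u\le1$ and $\divv\nu_w\le1$, then $\divv\nu_{\min\{u,w\}}\le1$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a test function and $h=\min\{1,(u-w)_+/\eps\}$. Test the first inequality with $\chi(1-h)$, the second one with $\chi h$, and add. This gives
\[
-\int\escpr{(1-h)\nu_u+h\nu_w,\nh\chi}\,dv+\int\chi\,\escpr{\nu_u-\nu_w,\nh h}\,dv\le\int\chi\,dv.
\]
The second integral is non-negative, since $\escpr{\nu_u-\nu_w,\nh u-\nh w}\ge0$. Discard it and let $\eps\to0$.
\end{proof}

\subsection{A volume dichotomy}

The next lemma is De Giorgi's density argument with an error term.

\begin{lemma}
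\label{lem:dichotomy}
There are $c_1,C_1>0$, depending only on $\G$, with the following property. Let $a\ge0$, and let the characteristic function of $Z$ be the pointwise limit on $B_{1/2}$ of locally Lipschitz functions $v$ with values in $[0,1]$ satisfying
\begin{equation}
\label{eq:cacc}
\int\chi\,|\nh v|\,dv\le a+\int v\,(|\nh\chi|+\chi)\,dv
\end{equation}
for all test functions $0\le\chi\le1$ supported in $B_{1/2}$. Then either $|Z\cap B_{1/2}|\ge c_1$, or $|Z\cap B_{1/4}|^{(Q-1)/Q}\le2C_1a$.
\end{lemma}

\begin{proof}
Let $C_1=2C_S$ and $m(r)=|Z\cap B_r|$. Apply \eqref{eq:sobolev} to $\chi v$, use \eqref{eq:cacc}, and pass to the limit in $v$. Taking for $\chi$ cut-off functions of $d(0,\cdot)$ we obtain
\[
m(r)^{(Q-1)/Q}\le C_1\big(a+m'(r)+m(r)\big)\qquad\text{for a.e. }r<1/2.
\]
Suppose that the second alternative fails, and that $m(1/2)^{1/Q}\le1/(4C_1)$. On $(1/4,1/2)$ we then have $m>0$, $C_1a\le\frac12m^{(Q-1)/Q}$ and $C_1m\le\frac14m^{(Q-1)/Q}$. So $(m^{1/Q})'\ge1/(4C_1Q)$ on this interval. The lemma follows with $c_1=(16C_1Q)^{-Q}$.
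\end{proof}

\subsection{Screw motions in $\hh^n$}
\label{sub:screw}

We write $\hh^n=\cc^n\times\rr$, with coordinates $z_j=x_j+iy_j$ and $t$. Its first layer is spanned by the fields $\ptl_{x_j}+y_j\ptl_t$ and $\ptl_{y_j}-x_j\ptl_t$, and is identified in this way with $\cc^n$. We allow any inner product on it. By Williamson's normal form, after an automorphism we may assume that this inner product is invariant under multiplication by $e^{i\sigma}$. Then the \emph{screw motions} $(z,t)\mapsto(e^{i\sigma}z,t-\sigma)$ are isometries. Their orbits are the fibers of
\[
\mathsf p:\hh^n\to\cc^n,\qquad \mathsf p(z,t)=w:=e^{it}z.
\]

Let $\bb_r\subset\cc^n$ be the open Euclidean ball of radius $r$ about the origin. We denote the Euclidean inner product by a dot, the Euclidean gradient by $D$, and the norm dual to the given one by $\|\cdot\|$. For a function $u$ on $\hh^n$ we have $|\nh u|=\|D_zu-(\ptl_tu)\,iz\|$. Hence
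\[
|\nh(f\circ\mathsf p)|=\Phi_w(Df),\qquad\Phi_w(\xi):=\|\xi-(\xi\cdot iw)\,iw\|.
\]
Let $0<|w|<1$, and write $\xi=\xi'+b\,iw/|w|$ with $\xi'\cdot iw=0$. Then
\begin{equation}
\label{eq:Phi}
C^{-1}\Phi_w(\xi)\le|\xi'|+(1-|w|^2)\,|b|\le C\,\Phi_w(\xi).
\end{equation}
For a hypersurface $M\subset\bb_1$ with Euclidean unit normal $\mathbf n$, we define the measure $dJ=\Phi_w(\mathbf n)\,d\hm^{2n-1}$. On $\bb_1$, the function $\Phi_w^2$ is a positive definite quadratic form, with a smooth matrix $\beta(w)$. So $J$ is the area functional of the smooth Riemannian metric $(\det\beta)^{1/(2n-1)}\beta^{-1}$ on $\bb_1$.

\begin{lemma}
\label{lem:screw}
Let $M\subset\bb_1$ be a smooth embedded hypersurface which is a critical point of $J$. Then $\mathsf p^{-1}(M)$ has no singular points and satisfies $H=0$. In the coordinates $(w,t)$ its area measure is a constant multiple of $dJ\,dt$.
\end{lemma}

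\begin{proof}
Let $f$ be a local defining function of $M$, and $u=f\circ\mathsf p$. There are no singular points because $\Phi_w(Df)>0$. The change of variables $(z,t)\mapsto(w,t)$ preserves Lebesgue measure, so \eqref{eq:coarea} gives the area measure. The function $\divv\nu_u$ is invariant under screw motions, and can be written as $h\circ\mathsf p$. Integrating by parts over one period $0<t<2\pi$ we find, for every smooth compactly supported $\psi$,
\[
\frac{d}{d\eps}\Big|_{\eps=0}\int\Phi_w(Df+\eps D\psi)\,dw=-\int h\psi\,dw.
\]
So $h$ is the Euler--Lagrange expression of $J$ on the level sets of $f$, and it vanishes on $M$.
\end{proof}

\section{Proof of the area bound}
\label{sec:area}

\begin{theorem}
\label{th:area}
For every Carnot group $\G$ there is a constant $c>0$ with the following property. Let $\Sg$ be a $C^2$ hypersurface properly immersed in $B(p,r)$, with $p\in\Sg$ and mean curvature bounded by $1/r$. Then
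\[
A(\Sg)\ge c\,r^{Q-1}.
\]
\end{theorem}

\begin{proof}
Fix a right-invariant Riemannian metric on $\G$, with distance $d_R$. For a unit vector $e\in T_0\G$, let $\ga_e$ be the geodesic with $\ga_e(0)=0$ and $\dot\ga_e(0)=e$. Let $\xi_e(\tau)\in T_0\G$ be the left translate of $\dot\ga_e(\tau)$ to the identity. Choose $\rho\in(0,1/8)$ so that $3^Q|B_1|\,\rho<c_1$, with $c_1$ as in Lemma~\ref{lem:dichotomy}. Then choose $s_0>0$ so small that
\begin{enumerate}
\item $\xi_e(\tau)$ is not orthogonal to $e$, for $0\le\tau\le s_0$ and every unit vector $e$;
\item $d(y,gy)<\rho$ whenever $y\in\overline B_1$ and $d_R(g,0)\le s_0$.
\end{enumerate}
These constants depend only on $\G$.

In the first three steps we assume that $\Sg$ is properly immersed in a neighborhood of $\overline B_1$, contains $0$, and has mean curvature bounded by $1$. We set
\[
u(x):=d_R(x,\Sg\cap\overline B_1),\qquad\Om:=\{x\in B_{1/2}:0<u(x)<s_0\}.
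\]
By right invariance,
\begin{equation}
\label{eq:translate}
u(gy)\le d_R(g,0)\qquad\text{for all }g\in\G,\ y\in\Sg\cap\overline B_1.
\end{equation}

\emph{Step 1. We have $\divv\nu_u\le1$ in $\Om$.} Let $x\in\Om$ and let $y$ be a nearest point to $x$. By (2), $y\in B_{3/4}$. A minimizing geodesic from $y$ to $x$ has the form $\tau\mapsto\ga_e(\tau)y$, $0\le\tau\le u(x)$. If $S$ is an embedded piece of $\Sg$ through $y$, then $T_yS$ is the right translate of $e^\perp$. Consider the map
\[
(\tau,y')\mapsto\ga_e(\tau)\,y',\qquad y'\in S,
\]
near the point $(u(x),y)$. After left translation by $\ga_e(u(x))^{-1}$, its derivative in $\tau$ is the right translate of $\xi_e(u(x))$ by $y$. By (1) this vector is transversal to $S$, so the map is a local diffeomorphism. Hence
\[
\varphi_x(\ga_e(\tau)\,y'):=\tau
\]
defines a foliation by translates of $\Sg$ near $x$. We have $\varphi_x(x)=u(x)$, and \eqref{eq:translate} shows that $\varphi_x\ge u$ near $x$.

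The parameters $(y,e,u(x))$ range in a compact set, since the immersion is proper. Therefore every point of $\Om$ is the center of a small coordinate ball $U\subset\Om$ such that all the functions $\varphi_x$, $x\in U$, are defined on $U$, are uniformly bounded in $C^2(U)$, and satisfy $\varphi_x\ge u$ on $U$. The size of $U$ and the $C^2$ bound depend on $\Sg$, but they will not enter the estimates.

Take a sequence $(x_j)$ dense in $U$, and let $u_j=\min\{\varphi_{x_1},\dots,\varphi_{x_j}\}$. By Lemmas~\ref{lem:foliation} and \ref{lem:min}, $\divv\nu_{u_j}\le1$ in $U$. The functions $u_j$ are uniformly semiconcave and converge to $u$ locally uniformly. So $u$ is semiconcave, and $\nabla u_j\to\nabla u$ a.e. As $u$ is a distance function, $\nabla u\neq0$ a.e.\ in $U$, and Lemma~\ref{lem:nonzero} gives $\nh u\neq0$ a.e. Hence $\nu_{u_j}\to\nu_u$ a.e., and $\divv\nu_u\le1$ in $U$. A partition of unity completes the step.

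\emph{Step 2. The set $Z:=\{u\le s_0/2\}$ satisfies the hypotheses of Lemma~\ref{lem:dichotomy} with $a=2A(\Sg\cap B_1)$.} Let $v=\theta(u)$, where $\theta$ is Lipschitz and non-increasing, equals $1$ on $[0,s_0/2]$, and vanishes on $[3s_0/4,\infty)$. The characteristic function of $Z$ is a pointwise limit of such functions. Let $\chi$ be as in \eqref{eq:cacc}. For small $\eps>0$, we test the inequality of Step~1 with
\[
\chi\,v\,\min\{1,(u/\eps-1)_+\},
\]
which has compact support in $\Om$. Since $\escpr{\nu_u,\nh v}=-|\nh v|$, we obtain
\begin{equation}
\label{eq:test}
\int\chi\,|\nh v|\,dv\le\frac1\eps\int_{\{\eps<u<2\eps\}}\chi\,|\nh u|\,dv+\int v\,(|\nh\chi|+\chi)\,dv.
\end{equation}

To estimate the first term on the right, take a partition of unity $(\beta_i)$ on the immersed manifold, subordinate to small embedded pieces $S_i$. Finitely many pieces suffice near $\overline B_{3/4}$. Let $u_i$ be the signed $d_R$-distance to $S_i$, and $P_i$ the nearest point projection. Suppose that $u$ is small and differentiable at $x$, and that a chosen nearest point of $x$ lies in $\supp\beta_i$. Then that point is $P_i(x)$, and $u=|u_i|$, $\nabla u=\pm\nabla u_i$ at $x$. So the term in question is at most
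\[
\sum_i\frac1\eps\int_{\{\eps<|u_i|<2\eps\}}\chi\,(\beta_i\circ P_i)\,|\nh u_i|\,dv.
\]
By \eqref{eq:coarea} this converges to $2\int_\Sg\chi\,dA\le a$ as $\eps\to0$. Thus \eqref{eq:test} gives \eqref{eq:cacc}.

\emph{Step 3. There is $c_2>0$, depending only on $\G$, such that for $0<c\le c_2$ the following holds: if $A(\Sg\cap B_1)<c$, then}
\begin{equation}
\label{eq:smaller}
A(\Sg\cap B(y,\rho))<c\,\rho^{Q-1}\qquad\text{\emph{for some} }y\in\Sg\cap B_{3/4}.
\end{equation}
Assume that \eqref{eq:smaller} fails, and take a maximal $2\rho$-separated subset of $\Sg\cap B_{3/4}$. The balls of radius $\rho$ about its points are disjoint and contained in $B_1$, so it has at most $\rho^{1-Q}$ points. By (2), the balls of radius $3\rho$ about these points cover $Z\cap B_{1/2}$. Hence
\[
|Z\cap B_{1/2}|\le3^Q|B_1|\,\rho<c_1.
\]
By Step~2 and Lemma~\ref{lem:dichotomy}, $|Z\cap B_{1/4}|^{(Q-1)/Q}\le4C_1c$. On the other hand $0\in\Sg$, so $Z$ contains the $d_R$-ball of radius $s_0/2$ about $0$. This ball meets $B_{1/4}$ in a set of positive volume depending only on $\G$. We reach a contradiction if $c_2$ is small enough.

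\emph{Step 4. Conclusion.} Let $c\le c_2$, and let $\Sg$ be as in the statement, with $A(\Sg)<c\,r^{Q-1}$. We may decrease $r$ slightly, and apply Step~3 repeatedly after translations and dilations. We obtain nested balls $B(y_j,r_j)$, with $y_j\in\Sg$ and $r_j\to0$, such that
\begin{equation}
\label{eq:nested}
A(\Sg\cap B(y_j,r_j))<c\,r_j^{Q-1}.
\end{equation}
By properness, a subsequence of $(y_j)$ converges in the immersed manifold. Near the limit, take an embedded piece $S$ and a foliation by translates $\varphi$ with $S=\{\varphi=0\}$. For large $j$ in the subsequence, $y_j\in S$ and $B(y_j,r_j)$ lies in the domain of $\varphi$.

Translate and dilate this ball to $B_1$. Then $|\divv\nu_\varphi|\le1$ in $B_1$ by Lemma~\ref{lem:foliation}. Testing with $\chi v$, where $v=\theta(\varphi)$ and $\theta:\rr\to[0,1]$ is monotone and Lipschitz, gives \eqref{eq:cacc} with $a=0$. Both $\{\varphi>0\}$ and $\{\varphi<0\}$ meet $B_{1/4}$ in sets of positive volume. So, by Lemma~\ref{lem:dichotomy}, both have volume at least $c_1$ in $B_1$. By \eqref{eq:relative}, $A(S\cap B_1)\ge c_3$, where $c_3>0$ depends only on $\G$. This contradicts \eqref{eq:nested} if $c=\min\{c_2,c_3\}$.
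\end{proof}

\begin{corollary}
\label{cor:compact}
Let $\La>0$, and let $c$ be the constant of Theorem~\ref{th:area}.
\begin{enumerate}
\item If $\Sg\subset\G$ is compact, connected, without boundary, and has mean curvature bounded by $\La$, then $A(\Sg)\ge c\,\La^{1-Q}$ and $\diam\Sg\le2c^{-1}\La^{Q-2}A(\Sg)$.
\item Let $\Sg_j$ be properly immersed in an open set $\Om$, with mean curvature bounded by $\La$, and assume that their area measures converge to a Radon measure $\mu$ on $\Om$. Then $\Sg_j$ converges to $\supp\mu$ locally in the Hausdorff sense, and $\supp\mu$ has locally finite $(Q-1)$-dimensional Hausdorff measure for $d$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), connectedness provides at least $\max\{1,\frac12\La\diam\Sg\}$ disjoint balls of radius $1/\La$ centered on $\Sg$. Apply Theorem~\ref{th:area} to each of them. In (2), let $p\in\Om$ be a limit of points of a subsequence of $(\Sg_j)$. The theorem gives $\mu(\overline B(p,r))\ge c\,r^{Q-1}$ for $r\le1/\La$ with $\overline B(p,r)\subset\Om$, and so $p\in\supp\mu$. Conversely, every point of $\supp\mu$ is a limit of points of $\Sg_j$. The last assertion follows from the lower bound for $\mu$ and the $5r$-covering lemma.
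\end{proof}

\section{Failure of the isoperimetric inequality}
\label{sec:counter}

We shall say that a hypersurface is \emph{regular minimal} if it is $C^\infty$, embedded and two-sided, has no singular points, and satisfies $H=0$.

\begin{theorem}
\label{th:counter}
Let $\G$ be a non-abelian Carnot group and $\eps>0$. Then there is a compact connected regular minimal hypersurface $\Sg\subset\G$, with smooth boundary, such that
\[
A(\Sg)=1,\qquad L(\ptl\Sg)<\eps.
\]
If $\G=\hh^n$, $n\ge2$, there is also a compact connected regular minimal hypersurface $\Sg\subset B_1$, with smooth boundary, such that $L(\ptl\Sg)<\eps\,A(\Sg)$.
\end{theorem}

The main part of the proof is the following construction. Below, $c$ and $C$ denote positive constants independent of $R$.

\begin{lemma}
\label{lem:construction}
Consider $\hh^n$, $n\ge2$, with any inner product on its first layer. For every large integer $R$ there are a regular minimal hypersurface $S\subset\hh^n$ and a smooth function $f:S\to[0,1]$, with compact support contained in $B_{C\sqrt R}$, such that
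\[
cR^3\le A(\{f=1\})\le A(\supp f)\le CR^3,\qquad\int_S|\nt f|\,dA\le CR^2.
\]
\end{lemma}

\begin{proof}
We use the notation of \S\ref{sub:screw}. Let
\[
k=R^2,\qquad\zeta=e^{i\pi/k},\qquad\bb=\bb_{1-1/R}.
\]
For a set $F$ of finite Euclidean perimeter, $J(F,U)$ denotes the $J$-measure of its reduced boundary $\ptl^*F$ in $U$. Let $\mathcal C$ be the class of sets $F\subset\bb$ of finite perimeter such that
\[
\zeta F=\bb\setminus F\quad\text{up to a null set}.
\]
This class contains $\{\operatorname{Re}w_1^k>0\}\cap\bb$, and the condition defining it is preserved under $L^1$ convergence. Since $J$ is the area of a smooth Riemannian metric on $\overline\bb$, there is a set $F$ minimizing $J(\cdot,\bb)$ in $\mathcal C$.

\emph{Step 1. Regularity.} Every point of $\bb\setminus\{0\}$ has a neighborhood whose $2k$ images under the powers of $\zeta$ are disjoint. Any compactly supported modification of $F$ in this neighborhood extends to a competitor in $\mathcal C$. As $J$ is invariant under multiplication by $\zeta$ and under taking complements, $F$ is a local perimeter minimizer in $\bb\setminus\{0\}$.

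By the regularity theorem in codimension one \cite[\S37]{simon}, the support of the perimeter of $F$ in $\bb\setminus\{0\}$ is the union of a smooth embedded two-sided hypersurface $M$, critical for $J$, and a relatively closed set $K$ of Hausdorff dimension at most $2n-8$. The set $K$ is empty for $n\le3$. By Lemma~\ref{lem:screw}, $S:=\mathsf p^{-1}(M)$ is regular minimal.

\emph{Step 2. Lower bound.} Let $U_0=\{1/4<|w|<1/2\}$. The rotation by $\zeta$ is the flow at time $\pi/k$ of the divergence-free vector field $iw$, which preserves $U_0$. Hence
\[
|U_0|=\int_{U_0}|\mathbf 1_F(\zeta w)-\mathbf 1_F(w)|\,dw\le\frac\pi k\int_{\ptl^*F\cap U_0}|\mathbf n\cdot iw|\,d\hm^{2n-1}.
\]
By \eqref{eq:Phi} we get
\begin{equation}
\label{eq:lower}
J(F,U_0)\ge cR^2.
\end{equation}

\emph{Step 3. Upper bounds.} We claim that for every shell $U=\{r_1<|w|<r_2\}\subset\bb$, with $r_1\ge0$,
\begin{equation}
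\label{eq:upper}
J(F,U)\le C\int_U\frac{R^2(1-|w|^2)+R}{|w|}\,dw+C\,r_2^{2n-1}.
\end{equation}
Consider the random homogeneous polynomial
\[
P(w)=\sum_{|\alpha|=k}c_\alpha\,(k!/\alpha!)^{1/2}\,w^\alpha,
\]
where the $c_\alpha$ are independent standard complex Gaussian variables. Its covariance is $(\sum_jw_j\overline{w}'_j)^k$, so its law is invariant under the unitary group. At $w=(r,0,\dots,0)$ we have
\[
\frac{\ptl_1P}{P}=\frac kr,\qquad\frac{\ptl_jP}{P}=\frac{\sqrt k}{r}\,\frac{b_j}{b_1},\quad j=2,\dots,n,
\]
where $b_j$ is the variable $c_\alpha$ attached to the monomial $w_1^{k-1}w_j$. The differential of $\arg P$ is $\operatorname{Im}(dP/P)$. So the component of $D\arg P$ along $iw/|w|$ is $k/r$. Its remaining part has expected norm at most $C\sqrt k/r$, because $b_1,\dots,b_n$ are independent and $|b_1|^{-1}$ has finite expectation. By unitary invariance the same holds at every $w$ with $|w|=r$. By \eqref{eq:Phi}, there is a polynomial $P\neq0$ for which $\int_U\Phi_w(D\arg P)\,dw$ is bounded by the first term on the right of \eqref{eq:upper}.

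Let $F_\sigma=\{\operatorname{Re}(e^{i\sigma}P)>0\}$. The zero set of $P$ is negligible for $\hm^{2n-1}$, so the coarea formula for $\arg P$, with values in $\rr/\pi\mathbb Z$, gives
\[
\int_0^\pi J(F_\sigma,U)\,d\sigma\le\int_U\Phi_w(D\arg P)\,dw.
\]
Choose $\sigma$ for which $J(F_\sigma,U)$ is at most the average. Since $P(\zeta w)=-P(w)$, the set $(F\setminus U)\cup(F_\sigma\cap U)$ belongs to $\mathcal C$. The new boundary created on $\ptl U$ has $J$-measure at most $Cr_2^{2n-1}$. The minimality of $F$ now implies \eqref{eq:upper}.

We record three cases of \eqref{eq:upper}:
\begin{equation}
\label{eq:three}
J(F,\bb)\le CR^2,\qquad J(F,\bb\setminus\overline\bb_{1-2/R})\le C,\qquad J(F,\bb_r)\le CR^2r^{2n-1}.
\end{equation}
In the second one, the shell has volume at most $C/R$, and the integrand is at most $CR$ on it.

\emph{Step 4. Cutting off.} Let $\eta_0$ be a smooth radial function with values in $[0,1]$ and compact support in $\bb\setminus\{0\}$, equal to $1$ for $r\le|w|\le1-2/R$. We can require $|D\eta_0|\le C/r$ on $\bb_r$, and $|D\eta_0|\le CR$ elsewhere. By \eqref{eq:three},
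\[
\int_M|D\eta_0|\,dJ\le CR+CR^2r^{2n-2}.
\]
As $n\ge2$, we may fix $r<1/4$ so small that the right side is at most $CR$.

The compact set $K\cap\supp\eta_0$ is negligible for $\hm^{2n-2}$. So it is covered by finitely many balls with radii $\delta_j$ such that $\sum_j\delta_j^{2n-2}$ is as small as we wish. By local minimality, the $J$-measure of $M$ in each doubled ball is at most a fixed multiple of $\delta_j^{2n-1}$. Multiply $\eta_0$ by the usual cut-off functions vanishing on these balls. Using \eqref{eq:lower}, we get a function $\eta$ whose restriction to $M$ has compact support, and such that
\[
\int_M|D\eta|\,dJ\le CR,\qquad J(M\cap\{\eta=1\})\ge cR^2.
\]

Finally, let $\theta:\rr\to[0,1]$ be smooth, equal to $1$ on $[-R,R]$ and supported in $[-R-1,R+1]$, with $\int|\theta'|=2$. Set $f=(\eta\circ\mathsf p)\,\theta(t)$ on $S$. Its support lies in $\{|z|\le1,\,|t|\le R+1\}\subset B_{C\sqrt R}$. For $|z|\le1$ we have $|\nh t|\le C$ and $|\nh(\eta\circ\mathsf p)|\le C\,|D\eta|\circ\mathsf p$. By Lemma~\ref{lem:screw} and \eqref{eq:three},
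\[
\int_S|\nt f|\,dA\le CR\int_M|D\eta|\,dJ+C\,J(M)\le CR^2.
\]
In the same way, $A(\{f=1\})\ge cR^3$ and $A(\supp f)\le CR^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:counter}]
Choose a non-zero linear form $\ell$ on $V_2$, and let $V_1^0$ be the kernel of the skew-symmetric form $\ell([\cdot,\cdot])$ on $V_1$. The quotient of the Lie algebra by the ideal $V_1^0\oplus\ker\ell\oplus V_3\oplus\dots\oplus V_s$ is a Heisenberg algebra. So we have a surjective homomorphism $\Pi:\G\to\hh^n$ for some $n\ge1$. We give the first layer of $\hh^n$ the quotient inner product.

For each large integer $R$ there are a regular minimal hypersurface $S\subset\hh^n$ and a smooth function $f:S\to[0,1]$, compactly supported in $B_{CR}$, such that
\begin{equation}
\label{eq:b}
cR^{b+1}\le A(\{f=1\})\le A(\supp f)\le CR^{b+1},\qquad\int_S|\nt f|\,dA\le CR^b,
\end{equation}
for an exponent $b<2n$. When $n\ge2$ this is Lemma~\ref{lem:construction}, with $b=2$. When $n=1$ we may assume, after an automorphism, that the inner product is the standard one. We then take the plane $S=\{x=0\}$, whose only horizontal direction is $\ptl_y$, and $f=\theta(y/R)\,\theta(t)$ for a fixed bump function $\theta$. This gives \eqref{eq:b} with $b=0$.

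Let $\widehat S=\Pi^{-1}(S)$. Take an orthonormal basis of $V_1$ formed by a basis of $V_1^0$ and a basis of its orthogonal complement. For any function $\varphi$ on $\hh^n$, we see in this basis that
\[
|\nh(\varphi\circ\Pi)|=|\nh\varphi|\circ\Pi,\qquad\divv\nu_{\varphi\circ\Pi}=(\divv\nu_\varphi)\circ\Pi.
\]
So $\widehat S$ is regular minimal, and $|\nt(f\circ\Pi)|=|\nt f|\circ\Pi$. By \eqref{eq:coarea}, the area measure of $\widehat S$ is obtained by integrating a Haar measure on the fibers of $\Pi$ against the area measure of $S$.

The kernel of $\Pi$ has homogeneous dimension $q=Q-2n-2$. By lifting horizontal curves, each fiber over $\supp f$ meets $B_{CR}$. So its intersections with $B_{2CR}$ and with $B_{4CR}$ have Haar measure comparable to $R^q$. Let $\chi:\G\to[0,1]$ be smooth, equal to $1$ on $B_{2CR}$ and supported in $B_{4CR}$, with $|\nh\chi|\le C/R$. By \eqref{eq:b}, the function $\hat f=\chi\cdot(f\circ\Pi)$ on $\widehat S$ satisfies
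\[
A(\{\hat f=1\})\ge cR^{b+q+1},\qquad\int_{\widehat S}|\nt\hat f|\,dA\le CR^{b+q}.
\]

By \eqref{eq:coarea} and Sard's theorem, there is a regular value $\tau\in(0,1)$ of $\hat f$ such that $\Sg=\{\hat f\ge\tau\}$ has $L(\ptl\Sg)\le CR^{b+q}$. Since $b+q-(Q-2)=b-2n$, we get
\[
\frac{L(\ptl\Sg)}{A(\Sg)^{(Q-2)/(Q-1)}}\le C\,R^{(b-2n)/(Q-1)}.
\]
The right side is less than $\eps$ for large $R$. The function $A\mapsto A^{(Q-2)/(Q-1)}$ is subadditive, so the quotient on the left is also less than $\eps$ for some connected component of $\Sg$. This quotient is invariant under dilations, and we dilate the component to have area one. This proves the first assertion.

If $\G=\hh^n$, $n\ge2$, take in the same way a superlevel set $\Sg$ of the function $f$ in Lemma~\ref{lem:construction}. It is contained in $B_{C\sqrt R}$, and $L(\ptl\Sg)\le CR^{-1}A(\Sg)$. The same inequality holds for one of its components. After dilating this component into $B_1$, the quotient $L/A$ is at most $CR^{-1/2}$.
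\end{proof}

\begin{corollary}
\label{cor:closed}
Let $\G$ be a non-abelian Carnot group and $\eps>0$. Then $\G$ contains a smooth compact embedded hypersurface without boundary, of area one, such that $\int|H|\,dA<\eps$.
\end{corollary}

\begin{proof}
Let $\Sg$ be given by the first part of Theorem~\ref{th:counter}, with $\eps/(6\pi)$ in place of $\eps$. By construction, $\Sg=\{\varrho\ge0\}$ in a slightly larger regular minimal hypersurface $S$, where $\varrho$ is smooth and has $0$ as a regular value. Extend the horizontal unit normal of $S$ to a smooth horizontal unit field $V$. Near $\Sg$, let $\varphi$ be the time of the flow of $V$ starting from $S$, and extend $\varrho$ to be constant along this flow. Then $V\varphi=1$ and $V\varrho=0$. On $S$ we have $\nh\varphi=V$ and $\nh\varrho=\nt\varrho$.

For small $\delta>0$, let $\psi=\varphi^2-\delta^2\varrho$. The set $\Sg_\delta=\{\psi=0\}$ is a smooth closed embedded hypersurface, the union of the graphs $\varphi=\pm\delta\sqrt\varrho$ over $\Sg$. By \eqref{eq:coarea}, the area element of each graph is
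\[
(1+O(\delta))\,\frac{|\nh\psi|}{2|\varphi|}\,dA_\Sg.
\]
Since $|\nh\psi|\ge|V\psi|=2|\varphi|$, we have $A(\Sg_\delta)\ge1$ for small $\delta$. By \eqref{eq:H}, the integral of $|H|$ over each graph is $1+O(\delta)$ times the integral over $\Sg$ of
\[
\frac1{2|\varphi|}\,\Big|\tr_{\nu_\psi^\perp}\big(2X_i\varphi\,X_j\varphi+2\varphi\,X_iX_j\varphi-\delta^2X_iX_j\varrho\big)\Big|.
\]

The contribution of the third term is at most $C\delta/\sqrt\varrho$, and its integral tends to zero. That of the second term is bounded. It tends to zero in the interior of $\Sg$, because there $\nu_\psi\to\pm V$ and $S$ is minimal.

For the first term, let $h=|\nh\varphi\wedge\nh\varrho|$, so that $|\nh\varphi\wedge\nh\psi|=\delta^2h$. We may assume $|\nh\varphi|^2\le2$. Then
\[
|\nh\psi|^2\ge\max\{4\varphi^2,\delta^4h^2/2\}\ge(\varphi^2+\delta^4h^2)/3.
\]
So the contribution of the first term is
\[
\frac{\delta^4h^2}{|\varphi|\,|\nh\psi|^2}\le\frac{3\,\delta h^2}{\sqrt\varrho\,(\varrho+\delta^2h^2)}.
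\]
The right side increases with $h$, and tends to zero uniformly away from $\ptl\Sg$. For constant $h$, its integral with respect to $\varrho\in(0,\infty)$ is $3\pi h$. Moreover $h$ is continuous and equals $|\nt\varrho|$ on $\ptl\Sg$. Integrating in a collar of $\ptl\Sg$ and adding the two graphs, we conclude that
\[
\limsup_{\delta\to0}\int_{\Sg_\delta}|H|\,dA\le6\pi\,L(\ptl\Sg)<\eps.
\]
Dilating $\Sg_\delta$ down to area one does not increase this integral.
\end{proof}

\end{document}
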